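# The discrete Sine-β process and bulk universality for discrete β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The orthogonality measures of Shibukawa's multivariate Meixner, Charlier and Krawtchouk polynomials are discrete β-ensembles. We determine the microscopic bulk limit of such ensembles for every β > 0. We show that the infinite-particle version of their difference operator has exactly one reversible law of each density. This law, the discrete Sine-β process, is the fixed-energy bulk limit of discrete β-ensembles with general potentials. It is also the bulk limit of the Jack–Plancherel measure, which extends the Borodin–Okounkov–Olshanski theorem to all Jack parameters.

## 1. Introduction

Fix $\theta=\beta/2>0$. A *discrete β-ensemble* [2] with weight $w_N:\mathbb R\to[0,\infty)$ is a probability measure

$$\mathbb P_N(\ell)\propto\prod_{i<j}Q(\ell_j-\ell_i)\prod_{i=1}^Nw_N(\ell_i),\qquad Q(x)=\frac{\Gamma(x+1)\Gamma(x+\theta)}{\Gamma(x)\Gamma(x+1-\theta)},\tag{1}$$

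on sequences with $\ell_1\in\mathbb Z$ and $\ell_{i+1}-\ell_i\in\theta+\mathbb Z_{\ge0}$.

Shibukawa's orthogonality measures [19], in rank $N$ and multiplicity $d=\beta$, have this form. Their weights vanish for $x<0$ and are:

- Meixner: $c^x\,\Gamma(x+\alpha-\theta(N-1))/\Gamma(x+1)$.
- Charlier: $a^x/\Gamma(x+1)$.
- Krawtchouk: $(\frac p{1-p})^x/[\Gamma(x+1)\Gamma(b-x+1)]$ on $[0,b]$, where $b\in\theta(N-1)+\mathbb Z_{\ge0}$.

In each case

$$\frac{w_N(x+1)}{w_N(x)}=\frac{\kappa x+\tau_N}{x+1},\qquad \kappa=c,\ \ 0,\ \ -\frac p{1-p}\ \text{ respectively}.\tag{2}$$

Shibukawa asked for a theory valid for all β and for its probabilistic applications. His algebraic formulas now hold for all β by work of Kawamoto and Shibukawa [15]. We answer the basic probabilistic question: what do these measures look like on the scale of individual particles?

### Previous results

For β = 2 the bulk limit is the discrete sine process. This is due to Borodin–Okounkov–Olshanski [3] and Johansson [14], and to Baik–Kriecherbauer–McLaughlin–Miller [1] for general analytic potentials. For β = 1, 4 there are Pfaffian formulas [4].

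For general β, limit shapes and global fluctuations were obtained by Dołęga–Féray [9], Borodin–Gorin–Guionnet [2] and Borot–Gorin–Guionnet [5]. Guionnet and Huang [12] proved rigidity down to scales of $N^\varepsilon$ particles, and Tracy–Widom-β edge universality for β ≥ 1.

For continuous log-gases the bulk limit $\mathrm{Sine}_\beta$ was constructed in [17, 20]. It is universal [6], and it has been characterized by its free energy [10], by loop equations for rational β [7], and by Gibbs equations [21].

At the edge, the lattice disappears in the limit and one can compare with the continuous model. In the bulk it does not disappear. To my knowledge, even the existence of a bulk limit for general β was not known for any of the discrete models considered here.

### Results

Let $\mathbb G$ be the closure of $\mathbb Z+\theta\mathbb Z$ in $\mathbb R$. A *configuration* is a locally finite set $X\subset\mathbb G$ whose consecutive gaps lie in $\theta+\mathbb Z_{\ge0}$. The space $\Omega$ of configurations is compact in the vague topology.

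Fix $0<\rho<1/\theta$. Call $X$ *regular* if both $|X\cap[0,t]|$ and $|X\cap[-t,0]|$ equal $\rho t+O(t^\gamma)$ as $t\to\infty$, for some $\gamma<1$. The exponent and the constant may depend on $X$. For regular $X$ and $x\in X$ put

$$a_x=\prod_{y\in X\setminus\{x\}}\Big(1+\frac\theta{x-y}\Big),\qquad b_x=\prod_{y\in X\setminus\{x\}}\Big(1-\frac\theta{x-y}\Big).\tag{3}$$

Infinite products are principal values, that is, limits over $|y|\le L$.

Let $X^x$ be $X$ with $x$ moved to $x+1$. It is a configuration exactly when $a_x>0$, and terms with $a_x=0$ are omitted from all sums. Shibukawa's difference operators generate the $N$-particle chains in which $x$ jumps right at rate $(\kappa x+\tau_N)a_x$ and left at rate $xb_x$. Accordingly, call a law on regular configurations *reversible* if, for all Borel $f\ge0$,

$$\mathbb E\sum_{x\in X}a_xf(x,X^x)=\mathbb E\sum_{x\in X}b_xf(x-1,X).\tag{R}$$

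**Theorem 1.** For every $\theta>0$ and $0<\rho<1/\theta$ there is exactly one reversible probability law on regular configurations. We call it $\mathrm{dSine}_{\theta,\rho}$. It is invariant under translation by $\mathbb G$, it is tail trivial, and

$$\operatorname{Var}|X\cap[0,L]|\sim\frac2{\beta\pi^2}\log L\qquad(L\to\infty).$$

**Theorem 2 (universality).** Consider ensembles (1) and a point $u\in\mathbb R$. Assume:

1. $N^{-1}\sum_i\delta_{\ell_i/N}$ converges weakly in probability to a deterministic probability measure $\mu$.
2. $u$ is a Lebesgue point of the density of $\mu$, with value $\rho\in(0,1/\theta)$.
3. On a neighbourhood of $u$, the functions $\psi_N(t)=w_N(Nt+1)/w_N(Nt)$ are defined, uniformly Lipschitz, and converge uniformly to a positive function $\psi$.

Then for every sequence $x_N\in\mathbb G$ with $x_N/N\to u$, the set $\{\ell_i-x_N\}$ converges in law to $\mathrm{dSine}_{\theta,\rho}$.

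Assumption 1 is the usual law of large numbers [2, 5], and it forces $\mu$ to have a density at most $1/\theta$. Assumption 3 holds for $w_N(x)=e^{-NV(x/N)}$ when $V'$ is Lipschitz near $u$. The theorem needs no analyticity, convexity or one-cut condition, and no averaging over $x_N$.

**Theorem 3 (classical ensembles).** Take a Meixner, Charlier or Krawtchouk ensemble with $\kappa$ fixed and $\tau_N/N\to\tau$. Let $x_N\in\mathbb G$ with $x_N/N\to u>0$ and $\kappa u+\tau>0$. If

$$\frac{(1+\kappa)u+\tau-\theta(1-\kappa)}{\sqrt{u(\kappa u+\tau)}}=2\cos(\pi\theta\rho),\qquad 0<\rho<1/\theta,$$

then $\{\ell_i-x_N\}$ converges in law to $\mathrm{dSine}_{\theta,\rho}$.

The *Jack–Plancherel measure* on partitions of $n$ is

$$\mathbb M_n(\lambda)=\frac{n!\,\theta^n}{\prod_{\square\in\lambda}(\mathrm{arm}+\theta\,\mathrm{leg}+1)(\mathrm{arm}+\theta\,\mathrm{leg}+\theta)}.$$

**Theorem 4 (Jack–Plancherel).** Let $\lambda\sim\mathbb M_n$. Let $x_n\in\mathbb G$ with $x_n/\sqrt{\theta n}\to2\cos(\pi\theta\rho)$, where $0<\rho<1/\theta$. Then $\{\lambda_i-\theta(i-1)-x_n\}_{i\ge1}$ converges in law to $\mathrm{dSine}_{\theta,\rho}$.

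By [3], $\mathrm{dSine}_{1,\rho}$ is therefore the discrete sine process. For general θ we characterize the limit but do not give formulas for its correlation functions.

### Method

We use Nekrasov's equation [2] on the scale of single particles. It gives an optimal local law, by a variant of the moment method of Bourgade–Mody–Pain [8]. It also gives Gaussian height fluctuations, by Johansson's method [13].

The main step is uniqueness. Take independent samples of two reversible laws. With probability bounded below, their height difference is negative at the origin while its averages outside a large window are all positive. On that event we exchange the samples near the origin, using a long-range form of Sheffield's cluster swapping [18]. Thus two reversible laws are never mutually singular, and this forces them to be equal.

Apart from standard analysis, the proofs rely on two cited results: Griffiths' first inequality and Kerov's description of Jack–Plancherel growth. Both are stated where they are used.

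## 2. States

Put $\varphi=\pi\theta\rho\in(0,\pi)$ and write $z=v+i\eta$. In Sections 2–5, constants depend only on $\theta$, $\rho$ and any displayed subscripts, unless stated otherwise.

For $X\in\Omega$ let $\chi$ be the indicator of the union of the *rods* $[x-\theta,x]$, $x\in X$. The rods have disjoint interiors. The *height function* is

$$H(t)=\int_0^t(\chi-\theta\rho).$$

It is 1-Lipschitz, and $X$ is regular if and only if $H(t)=O(|t|^\gamma)$ for some $\gamma\in(0,1)$.

A *state* is a pair $\omega=(X,c)\in\Omega\times(0,\infty)$. For $\eta>0$ define

$$\log Y(z)=\log c+\int\Big(\frac1{z-t}+\frac t{1+t^2}\Big)\chi(t)\,dt.\tag{4}$$

Then $|Y(i)|=c$ and $\arg Y\in[-\pi,0]$. The rod at $x$ contributes a positive multiple of $(z-x+\theta)/(z-x)$, so $Y$ extends to a real meromorphic function. Define $a_x,b_x\ge0$ by

$$\operatorname{Res}_xY=\theta a_x,\qquad\operatorname{Res}_{x-\theta}(1/Y)=-\theta b_x,$$

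and set

$$\xi=\log Y+i\varphi,\qquad Z(z)=\frac1{Y(z+1-\theta)},\qquad P=Y+Z-2\cos\varphi,\qquad M=1+|P|.$$

If $a_x>0$, let $\omega^x$ be the state with configuration $X^x$ and function

$$Y(z)\Big(1+\frac\theta{(z-x-1)(z-x+\theta)}\Big).$$

Write $\nabla_xF=F(\omega^x)-F(\omega)$. Up to an additive constant, this move subtracts from $H$ a nonnegative bump of area $\theta$ supported in $[x-\theta,x+1]$.

A regular $X$ determines a *regular state*, with $Y(z)=\prod_{x\in X}\frac{z-x+\theta}{z-x}$. Its rates are (3), and moves preserve regular states. Integration by parts gives

$$\xi(z)=-\int\frac{H(t)}{(z-t)^2}\,dt.\tag{5}$$

Thus the regular state is the only state over $X$ with $\xi(i\eta)\to0$ as $\eta\to\infty$.

**Lemma 5.** Every state satisfies $|\xi'(z)|\le\pi/\eta$. For $\eta\ge1$:

- (a) $M\asymp|Y|+|Z|$.
- (b) $|\nabla_xY|+|\nabla_xZ|\le CM|z-x|^{-2}$, and $M(\omega^x)\asymp M(\omega)$.
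- (c) $\sum_x(a_x+b_x)|z-x|^{-2}\le CM/\eta$.
- (d) $|\xi|+|e^\xi-1|+|e^{-\xi}-1|\le C(|P|+1/\eta)$.

*Proof.* Differentiating (4) bounds $\xi'$. Hence $YZ=e^{O(1/\eta)}$, which gives (a). The multiplier defining $\omega^x$ and its reciprocal are both $1+O(|z-x|^{-2})$, which gives (b).

The functions $-Y$ and $Z$ have nonnegative imaginary part. Their Herglotz measures are $\theta\sum a_x\delta_x$ and $\theta\sum b_x\delta_{x-1}$. Taking imaginary parts gives (c).

For (d), note that

$$\frac{(Y-e^{-i\varphi})(Y-e^{i\varphi})}Y=Y+\frac1Y-2\cos\varphi=P+O(M/\eta).$$

Since $\operatorname{Im}Y\le0$, we have $|Y-e^{i\varphi}|\ge(1+|Y|)/C$. This bounds $|Y-e^{-i\varphi}|(1+|Y|^{-1})$, which equals $|e^\xi-1|+|e^{-\xi}-1|$. That sum controls $|\xi|$ because $|\operatorname{Im}\xi|<\pi$. ∎

By the bound on $\xi'$, the function $\xi$ grows at most logarithmically as $\eta\to0$. Its primitives therefore extend continuously to $\mathbb R$. Define

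$$W'=-\xi/\pi,\qquad W(0)=0,\qquad U=\operatorname{Im}W.$$

Then $\partial_vU$ is the Poisson integral of $\chi-\theta\rho$, so $U=H$ on $\mathbb R$. For a regular state, (5) gives $|\xi(z)|\le C_X|z|^\gamma/\eta$ when $\eta\ge1$. Hence $W(z)=O_X(|z|^\gamma\log|z|)$ at infinity, and $U$ is the Poisson integral of $H$.

For a regular state the two Herglotz representations have no linear term. So for nonreal $z,z'$,

$$P(z)-P(z')=\theta\sum_x\big[a_xk(x)-b_xk(x-1)\big],\qquad k(x)=\frac1{z-x}-\frac1{z'-x}.$$

Applying (R) to $f(x,X)=k(x)F(X)$ gives the *loop equation* of a reversible law:

$$\mathbb E[(P(z)-P(z'))F]=-\theta\,\mathbb E\sum_xa_xk(x)\nabla_xF.\tag{6}$$

By Lemma 5(c) and (R), all terms converge absolutely if $\eta\ge1$ and $\mathbb E[M(z)|F|]<\infty$.

## 3. The local law

Choose $\eta_0\ge1$ so that $|\nabla_xP|\le M/2$ for $\eta\ge\eta_0$. For such $z$, an integer $p\ge1$ and $L\ge1$, put

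$$\vartheta=(1+|P(z)|^2/L^2)^{-p},\qquad\Phi=\overline{P(z)}\,|P(z)|^{2p-2}\,\vartheta.$$

The mean value theorem and Lemma 5(b) give, uniformly in $L$,

$$|\nabla_x\Phi|\le C_p\frac M{|z-x|^2}(|P|+\eta^{-2})^{2p-2}\vartheta.\tag{7}$$

For fixed $L$ we also have

$$|\Phi|\le\frac{C_{p,L}}M,\qquad|\nabla_x\Phi|\le\frac{C_{p,L}}{M|z-x|^2}.\tag{8}$$

We say that a sequence of random states satisfies (LE) if, for all such $z,p,L$,

$$\mathcal L_n:=\mathbb E\Big[P\Phi+\theta\sum_x\frac{a_x\nabla_x\Phi}{z-x}\Big]\longrightarrow0.\tag{LE}$$

Write $O_*(t)$ for a random variable whose $L^p$ norm is at most $C_pt$ for every $p<\infty$.

**Proposition 6.** A sequence satisfying (LE) is tight. Every limit law is carried by regular states and satisfies, uniformly in $v$,

$$|\xi|+|e^{\xi}-1|+|e^{-\xi}-1|=O_*(1/\eta)\quad(\eta\ge1),\qquad\xi=O_*(\log(2/\eta))\quad(\eta\le1).\tag{9}$$

*Proof.* By (LE), (7) and Lemma 5(c),

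$$\mathbb E[|P|^{2p}\vartheta]\le C_p\eta^{-2}\,\mathbb E\big[M^2(|P|+\eta^{-2})^{2p-2}\vartheta\big]+o(1).\tag{10}$$

Separate the cases $|P|\ge A/\eta$ and $|P|<A/\eta$, with $A$ a large constant. For $\eta$ at least some $\eta_p$, this gives

$$C_p\eta^{-2}M^2(|P|+\eta^{-2})^{2p-2}\le\tfrac12|P|^{2p}+C_p'\eta^{-2p}.$$

Since $|P|^{2p}\vartheta$ is bounded, we can absorb the first term. Thus $\limsup_n\mathbb E[|P|^{2p}\vartheta]\le2C_p'\eta^{-2p}$, uniformly in $L$.

For $p=1$ this gives $\limsup_n\mathbb P(|P(i\eta_1)|>L)\le CL^{-2}$. By Lemma 5, a bound on $P(i\eta_1)$ bounds $c$ and $1/c$. This proves tightness.

The function $P(z)$ is continuous on states. Pass to a limit law and let $L\to\infty$ to get $\|P\|_{2p}\le C_p/\eta$ for $\eta\ge\eta_p$. Lemma 5(d) gives (9) in this range, and $|\xi'|\le\pi/\eta$ extends it to smaller $\eta$.

Integrating $\xi$ along the path $0\to i|t|\to t+i|t|\to t$ gives $H(t)=O_*(\log(2+|t|))$. Borel–Cantelli along the integers and the Lipschitz bound give $H(t)=O(|t|^{1/2})$ almost surely. Finally $\xi(i\eta)\to0$ in probability, so the state is almost surely the regular one. ∎

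**Corollary 7.** Every reversible law satisfies (9).

*Proof.* Apply (6) with $z'=z+iT$ and $F=\Phi h$, where $h=(1-|P(z')|)_+$. Lemma 5(b) gives $|\nabla_xh|\le C|z'-x|^{-2}$. So by (8),

$$|\nabla_xF|\le\frac{C_{p,L}}{M(z)|z-x|^2},\qquad |k(x)|\le\frac1{|z-x|},$$

uniformly in $T>0$. As $T\to\infty$, every regular state has $h\to1$ and $P(z')h\to0$, and both are bounded. By Lemma 5(c) and dominated convergence, the expectation in (LE) vanishes. Apply Proposition 6 to the constant sequence. ∎

## 4. Height fluctuations

Throughout this section $\nu$ is a reversible law.

### 4.1 Approximate Gaussian integration by parts

For $v\in\mathbb R$ and $1\le r<R$ put

$$S=U(v+ir)-U(v+iR)=\frac1\pi\int_r^R\operatorname{Re}\xi(v+i\eta)\,d\eta,$$

$$k_\eta(x)=\frac\eta{\eta^2+(x-v)^2},\qquad g(x)=\int_r^Rk_\eta(x)\,d\eta=\frac12\log\frac{R^2+(x-v)^2}{r^2+(x-v)^2}.$$

By (9) and Cauchy's formula, $\xi'=O_*(\eta^{-2})$. Therefore, for $\eta\ge1$,

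$$P(z)=e^{-i\varphi}(e^{\xi(z)}-1)+e^{i\varphi}(e^{-\xi(z+1-\theta)}-1)=-2i\sin\varphi\;\xi(z)+O_*(\eta^{-2}).$$

Equation (6) with $z'=\bar z$ reads $\mathbb E[F\operatorname{Im}P]=\theta\,\mathbb E\sum a_xk_\eta(x)\nabla_xF$. Integrating over $\eta\in[r,R]$ gives, for $F\in L^{4/3}$,

$$\mathbb E[SF]=-\frac\theta{2\pi\sin\varphi}\,\mathbb E\sum_xa_xg(x)\nabla_xF+O(\|F\|_{4/3}).\tag{11}$$

By (5), $\nabla_x\xi=\theta(z-x)^{-2}+O(|z-x|^{-3})$. Since $\operatorname{Re}(z-x)^{-2}=\partial_\eta k_\eta(x)$,

$$\nabla_xS=-\frac\theta\pi\big(k_r(x)-k_R(x)\big)+O\big(k_r(x)/r\big).\tag{12}$$

In particular $\nabla_xS$ is bounded.

Lemma 5(c) and (9) give $\sum_{x\in[j,j+1]}a_x=O_*(1)$. Hence for deterministic $f\ge0$,

$$\sum_xa_xf(x)=O_*\Big(\sum_{j\in\mathbb Z}\sup_{[j,j+1]}f\Big).\tag{13}$$

For example, $\sum a_xg(x)=O_*(R)$, and so $\sum a_xg(x)k_R(x)=O_*(1)$. We also have

$$\theta\sum_xa_xk_r(x)=-\operatorname{Im}Y(v+ir)=\sin\varphi+O_*(1/r)$$

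and $0\le\log(R/r)-g(x)\le\frac12\log(1+(x-v)^2/r^2)$. Combining these with (12) and (13),

$$\mathcal D:=-\frac\theta{2\pi\sin\varphi}\sum_xa_xg(x)\nabla_xS=\frac\theta{2\pi^2}\big(1+O_*(1/r)\big)\log\frac Rr+O_*(1).\tag{14}$$

The same estimates give $\sum a_xg(x)|\nabla_xS|=O_*(1+\log(R/r))$.

Now take $F=S^3$ in (11). Since $|\nabla_xF|\le C(1+S^2)|\nabla_xS|$,

$$\|S\|_4^4\le C\big(1+\log(R/r)\big)(1+\|S\|_4^2)+C\|S\|_4^3.$$

Thus $\|S\|_4\le C\sqrt{1+\log(R/r)}$. This implies a maximal inequality: for $T\ge3$,

$$\Big\|\sup_{0\le\eta\le T}|U(v+i\eta)-U(v+iT)|\Big\|_4\le C\sqrt{\log T}.\tag{15}$$

To see it, let $n=\lceil\log T\rceil$ and $V_j=U(v+ie^j)$. We have $\|V_j-V_k\|_4\le C|j-k|^{1/2}$, so dyadic chaining gives

$$\Big\|\max_{0\le j\le n}|V_j-V_0|\Big\|_4\le C\sum_{1\le 2^l\le n}(n2^{-l})^{1/4}2^{l/2}\le C\sqrt n.$$

By (9), the oscillation of $U(v+i\eta)$ on $[0,1]$ and on each $[e^j,e^{j+1}]$ is $O_*(1)$. The maximum of these oscillations has $L^4$ norm $O(n^{1/4})$. This proves (15).

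### 4.2 Deep dips have positive probability

Let $K$ be large, and set

$$s=\sqrt{\log K},\qquad\hat H=H-H(3K),\qquad\hat U=U-H(3K).$$

The *exterior averages* of a function $h$ are

$$A_r^\pm h=\int_0^\infty\frac r{(r+t)^2}\,h(\pm(K+t))\,dt,\qquad0<r\le2K.$$

**Proposition 8.** There are $B,c_0>0$, depending only on $\theta$ and $\rho$, with the following property. Let $\mathcal A$ be the event that all exterior averages of $\hat H$ lie in $[-Bs,Bs]$. Then for all large $K$,

$$\nu\big(\mathcal A,\ |\hat H(0)|\le Bs\big)\ge\tfrac12,\qquad\nu\big(\mathcal A,\ \hat H(0)\le-5Bs\big)\ge c_0.$$

*Proof.* Let $v\in\{0,\pm K\}$. Use (15) at $v$ and at $3K$, and (9) on the horizontal segment at height $3K$. This shows that $\sup_{0\le\eta\le3K}|\hat U(v+i\eta)|$ has $L^2$ norm $O(s)$.

The growth bound on $W$ allows us to rotate the contour in the exterior average:

$$A_r^+\hat H-\hat U(K+ir)=\operatorname{Im}\int_0^\infty\frac{ir}{(r+it)^2}\big(W(K+it)-W(K+ir)\big)\,dt.$$

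The right side has absolute value at most $\int_0^\infty|\xi(K+i\eta)|\min(\eta/r,r/\eta)\,d\eta$. By Cauchy–Schwarz, its square is at most

$$2\int_0^\infty|\xi(K+i\eta)|^2\min(\eta,2K)\,d\eta,$$

simultaneously for all $r\le2K$. By (9) this has expectation $O(\log K)$. The averages $A_r^-$ are treated in the same way.

Choose $B$ so that $\mathcal A\cap\{\sup_{0\le\eta\le3K}|\hat U(i\eta)|\le Bs\}$ has probability at least $1/2$. This proves the first claim.

For the second, use $S$ with $v=0$, $r=\log K$ and $R=K^{1/3}$. Fix a Lipschitz function $h$ with $1_{[-B,B]}\le h\le1_{[-2B,2B]}$, and put

$$G=1_{\mathcal A}\;h\big(\hat U(iR)/s\big).$$

Then $\mathbb EG\ge1/2$. A move at $|x|\le K/2$ leaves $\hat H$ unchanged outside $(-K,K)$, so it does not affect $\mathcal A$. It changes $\hat U(iR)$ by $O(1/R)$. For the other moves we use $g(x)\le R^2/x^2$. By (13),

$$\mathbb E\sum_xa_xg(x)|\nabla_xG|\le C(1/s+R^2/K)\le C.$$

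Apply (11) to $F=Ge^{itS/s}$. We have

$$\nabla_xF=\frac{it}sF\,\nabla_xS+O\big(t^2s^{-2}|\nabla_xS|+|\nabla_xG|\big),$$

and hence $\mathbb E[SF]=\frac{it}s\mathbb E[F\mathcal D]+O(1+t^2)$.

By (14), $\mathcal D/s^2\to\sigma^2:=\theta/(6\pi^2)$ in $L^1$. So $\phi(t)=\mathbb E[Ge^{itS/s}]$ satisfies $\phi'(t)=-\sigma^2t\phi(t)+o(1)$, locally uniformly in $t$. Therefore $S/s$ converges in law to $\mathcal N(0,\sigma^2)$ under the probability measure $G\,d\nu/\mathbb EG$. In particular,

$$\liminf_{K\to\infty}\nu(G>0,\ S<-8Bs)\ge\tfrac12\,\mathbb P\big(\mathcal N(0,\sigma^2)<-8B\big)>0.$$

On this event $\mathcal A$ holds and $\hat U(ir)<-6Bs$. Finally, (9) gives $\hat H(0)-\hat U(ir)=O_*(\log\log K)$, which is $o(s)$ in probability. ∎

## 5. Uniqueness

### 5.1 The Gibbs property

Suppose a particle can move from $y$ to $y+1$, and another particle sits at $x$. The functional equation of $\Gamma$ gives

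$$\log\frac{Q(|y+1-x|)}{Q(|y-x|)}=\log\frac{1+\frac\theta{y-x}}{1-\frac\theta{y+1-x}}=\int_{x-\theta}^x\Big(\frac1{y-t}+\frac1{y+1-\theta-t}\Big)dt.\tag{16}$$

Thus $a_y(X)/b_{y+1}(X^y)$ is the factor by which the move multiplies the formal weight $\prod Q$.

For a compact interval $\Lambda$, let $\mathcal F_\Lambda$ be generated by $X\setminus\Lambda$ and $|X\cap\Lambda|$. On regular configurations each atom of $\mathcal F_\Lambda$ is finite. Each atom is also connected by moves inside $\Lambda$: pushing the particles left, one at a time from the leftmost, leads to a unique minimal element.

Restricted to moves inside $\Lambda$, (R) is detailed balance for the conditional law on each atom. So (R) is equivalent to the following statement: for every $\Lambda$, the conditional law given $\mathcal F_\Lambda$ is proportional to $\prod Q$, with ratios of weights taken as principal values.

### 5.2 Swapping

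**Proposition 9.** If $\nu,\nu'$ are reversible and $f:\Omega\to[0,1]$ is continuous, then $\nu(f)-\nu'(f)\le1-c_0/2$.

*Proof.* Fix $\varepsilon>0$. By compactness there are $m$ and $\delta\in(0,1)$ such that $|f(X_1)-f(X_2)|\le\varepsilon$ whenever $X_1$ and $X_2+t_0$ agree on $[-m,m]$ for some $|t_0|\le\delta$.

Let $X\sim\nu$ and $X'\sim\nu'$ be independent, and let $K$ be large. Let $\mathcal F$ be generated by the two copies of $\mathcal F_{[-2K,2K]}$.

*Step 1: alignment.* Label $X=\{x_i\}$ and $X'=\{y_i\}$ increasingly, so that $x_0$ and $y_0$ are the first points to the right of $3K$. Modulo 1 we have $y_{i+k}-x_i\equiv y_0-x_0+k\theta$.

Any sufficiently long run of consecutive multiples of $\theta$ is $\delta$-dense in $\mathbb G/\mathbb Z$. We can therefore choose $\mathcal F$-measurable $k\in\mathbb Z$ and $|t_0|\le\delta$ such that $k\theta=3Bs+O_\delta(1)$ and

$$x_i':=y_{i+k}+t_0\in x_i+\mathbb Z\qquad\text{for all }i.$$

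Define the locally finite sum

$$D=\sum_iD_i,\qquad D_i(t)=\int_{-\infty}^t\big(1_{[x_i-\theta,x_i]}-1_{[x_i'-\theta,x_i']}\big).$$

Its derivative is the difference of the rod indicators of $X$ and $X'+t_0$, and $D(3K)=k\theta+O(1)$. Hence, uniformly on $\mathbb R$,

$$D=\hat H_X-\hat H_{X'}+3Bs+O_\delta(1).\tag{17}$$

Let $\mathcal E_\pm$ be the event that all exterior averages of $D$ are at least 1 and that $\pm D>0$ on $[-m,m]$.

Suppose $X$ lies in the second event of Proposition 8 and $X'$ lies in the first. By (17), the exterior averages of $D$ are at least $Bs-O_\delta(1)$, and $D(0)\le-Bs+O_\delta(1)$. Since $D$ is 1-Lipschitz, we conclude that for large $K$

$$\mathbb P(\mathcal E_-)\ge c_0/2.$$

*Step 2: clusters.* Put $\underline x_i=\min(x_i,x_i')$ and $\bar x_i=\max(x_i,x_i')$. If $x_i\ne x_i'$, then $D_i$ is nonzero exactly on $J_i=(\underline x_i-\theta,\bar x_i)$, where it has the sign of $x_i'-x_i$.

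If $i<j$ and $(x_i'-x_i)(x_j'-x_j)\le0$, then $\bar x_i$ and $\underline x_j$ belong to the same configuration, so $\bar x_i\le\underline x_j-\theta$. Terms $D_i$ of opposite signs therefore never overlap, and $\{D\neq0\}=\bigcup J_i$.

Call the components of $\{D\ne0\}$ *clusters*. A label $i$ belongs to the cluster containing $J_i$, and labels with $x_i=x_i'$ belong to none. Then

$$\bar x_i\le\underline x_j-\theta\qquad\text{whenever $i<j$ are not in a common cluster}.\tag{18}$$

A cluster is *free* if it is contained in $(-K,K)$. To *flip* a free cluster, exchange $x_i$ and $x_i'$ for all its labels. By (18) the result is again a pair of configurations. A flip stays in the same atom of $\mathcal F$, so it preserves $k$ and $t_0$. It changes the sign of $D$ on that cluster and leaves $D$ unchanged elsewhere.

Flips thus partition each atom of $\mathcal F$ into classes. Each class is parametrized by the signs of $D$ on its free clusters.

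*Step 3: the signs form a ferromagnet.* Fix a class that meets $\mathcal E_-$. Letting $r\to0$ in the exterior averages gives $D(\pm K)\ge1$. So the cluster containing $[-m,m]$ is free, and $D>0$ on every non-free cluster that meets $(-K,K)$.

By Section 5.1, the conditional law on the class is proportional to

$$\prod_{i<j}Q(x_j-x_i)\,Q(x_j'-x_i').$$

A pair of labels within one cluster contributes a constant.

Consider labels $i<j$ in different free clusters. They contribute

$$Q(\bar x_j-\bar x_i)\,Q(\underline x_j-\underline x_i)\quad\text{if the signs agree},\qquad Q(\bar x_j-\underline x_i)\,Q(\underline x_j-\bar x_i)\quad\text{otherwise}.$$

The four arguments are congruent modulo 1, and they are at least $\theta$ by (18). The first two lie between the last two and have the same sum. The ratio

$$\frac{Q(x+1)}{Q(x)}=\frac{1+\theta/x}{1-\theta/(x+1)}$$

decreases on $[\theta,\infty)$, so the first product is at least the second. The interaction between signs is therefore ferromagnetic.

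The remaining pairs act as external fields. Let $D_*$ be $D$ set to zero on the free clusters, so that $D_*$ is the sum of $D_j$ over labels outside free clusters. For $|v|<K$,

$$I(v):=\int\frac{D_*(t)}{(t-v)^2}\,dt\ \ge\ \frac{A^+_{K-v}D}{K-v}+\frac{A^-_{K+v}D}{K+v}\ >0,$$

because $D_*\ge0$ on $(-K,K)$ and $D_*=D$ outside.

Let $i$ lie in a free cluster. The sign $+$ means $x_i=\underline x_i$ and $x_i'=\bar x_i$. The contribution of the pairs $\{i,j\}$, with $j$ outside the free clusters, to the logarithm of (weight of $+$)/(weight of $-$) is

$$\sum_j\log\frac{Q(|\underline x_i-x_j|)\,Q(|\bar x_i-x_j'|)}{Q(|\bar x_i-x_j|)\,Q(|\underline x_i-x_j'|)}=\sum_{y=\underline x_i}^{\bar x_i-1}\big(I(y)+I(y+1-\theta)\big)\ \ge0.$$

Here $y$ runs in unit steps. The identity follows by telescoping, applying (16), and integrating $-D_*'(t)/(v-t)$ by parts. The points $v=y$ and $v=y+1-\theta$ lie in $J_i$, where $D_*$ vanishes. The boundary terms at infinity vanish by regularity.

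The signs therefore form a finite Ising model with nonnegative couplings and nonnegative fields. Griffiths' first inequality [11] states that every spin in such a model has nonnegative mean. Applied to the cluster containing $[-m,m]$, it gives

$$\mathbb P(\mathcal E_+\mid\text{class})\ge\mathbb P(\mathcal E_-\mid\text{class}).$$

*Step 4: conclusion.* Take two elements of this class, one in $\mathcal E_-$ and one in $\mathcal E_+$. On $[-m,m]$, the configuration $X$ of the first equals the configuration $X'+t_0$ of the second. Averaging over classes gives

$$\mathbb E[f(X);\mathcal E_-]\le\mathbb E[f(X');\mathcal E_+]+\varepsilon\le\nu'(f)+\varepsilon.$$

Hence $\nu(f)\le\nu'(f)+\varepsilon+1-c_0/2$. Let $\varepsilon\to0$. ∎

### 5.3 Proof of Theorem 1, apart from existence

Suppose $\nu\ne\nu'$ are reversible. They have the same conditional laws given each $\mathcal F_\Lambda$. So $d\nu/d(\nu+\nu')$ has an $\mathcal F_\Lambda$-measurable version for each $\Lambda$. The positive and negative parts of $\nu-\nu'$, normalized, then have those same conditional laws and are reversible. They are mutually singular, which contradicts Proposition 9. This proves uniqueness.

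Translating a reversible law by an element of $\mathbb G$ gives a reversible law. So does conditioning it on a tail event of positive probability. Uniqueness thus gives translation invariance and tail triviality.

For the variance, let $S_v$ and $g_v$ be as in Section 4.1, with $r=\log L$ and $R=L$. By (9),

$$H(L)=S_L-S_0+O_*(\log\log L).$$

Equations (11) and (14) give $\mathbb ES_v=O(1)$ and $\mathbb ES_v^2\sim\frac\theta{2\pi^2}\log L$.

For $|x|\le L/2$ we have $|\nabla_xS_L|\le C/L$, and for $|x|>L/2$ we have $g_0(x)\le C$. So (11)–(13) give $\mathbb E[S_0S_L]=O(\sqrt{\log L})$. Hence $\operatorname{Var}H(L)\sim\frac\theta{\pi^2}\log L$. Since $H(L)=\theta(|X\cap[0,L]|-\rho L)+O(1)$, the formula follows. ∎

## 6. Convergence

**Proposition 10.** Suppose a sequence of random states satisfies (LE), and

$$\mathbb E\sum_x\big[a_xf(x,\omega^x)-b_xf(x-1,\omega)\big]\to0\tag{AR}$$

for every continuous compactly supported $f$ on $\mathbb R\times\Omega\times(0,\infty)$. Then a reversible law exists, and the configurations converge to it in law.

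*Proof.* The sum in (AR) is a bounded function of $\omega$, because $\sum_{|x|\le m}(a_x+b_x)\le C_m(c+1/c)$ and a move changes $c$ by a bounded factor.

The sum is also continuous. When states converge, particle positions converge locally, and by (4) so do the residues. Whether a move is allowed is stable under limits, since every gap equals $\theta$ or is at least $\theta+1$.

By Proposition 6 the sequence is tight, and its limit laws are carried by regular states. For any limit law, the two sides of (R) define Radon measures that agree on continuous compactly supported functions. So every limit law is reversible, and uniqueness gives convergence. ∎

### 6.1 Proof of Theorem 4, and of existence in Theorem 1

For a partition $\lambda$ put $l_i=\lambda_i-\theta(i-1)$ and

$$\mathcal K_\lambda(z)=\frac1{z+\theta m}\prod_{i=1}^m\frac{z-l_i+\theta}{z-l_i}.$$

This does not depend on $m$ once $m$ is at least the number of rows. Kerov [16] proved that the expansions

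$$\mathcal K_\lambda(z)=\sum_i\frac{p_i(\lambda)}{z-l_i},\qquad\frac1{\mathcal K_\lambda(z)}=z-\theta|\lambda|\sum_i\frac{q_i(\lambda)}{z-l_i+\theta}$$

define the transition and cotransition probabilities of Jack–Plancherel growth. That is, $p$ and $q$ are probability vectors, and

$$\mathbb M_n(\lambda)\,p_i(\lambda)=\mathbb M_{n+1}(\lambda+e_i)\,q_i(\lambda+e_i).$$

To a partition of $n$ or of $n+1$ attach the state with

$$X=\{l_i-x_n\},\qquad Y(z)=\sqrt{\theta n}\,\mathcal K_\lambda(z+x_n).$$

Write $\mathbb E$ and $\mathbb E^+$ for expectation under $\mathbb M_n$ and $\mathbb M_{n+1}$. Adding a box is a move $\omega\to\omega^x$. Choosing $x$ with probability $\sqrt{\theta/n}\,a_x$ carries the first law to the second, and Kerov's identity becomes

$$\mathbb E\sum_xa_xf(x,\omega^x)=\frac n{n+1}\,\mathbb E^+\sum_xb_xf(x-1,\omega).\tag{19}$$

Moreover,

$$\theta\sum_x\frac{a_x}{z-x}=Y(z),\qquad\theta\sum_x\frac{b_x}{z-x+1}=\frac{z+x_n+1-\theta}{\sqrt{\theta n}}-Z(z).$$

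Taking $f=\theta\Phi/(z-x)$ in (19) gives

$$\mathcal L_n=\mathbb E^+G-\mathbb EG+o(1),\qquad G=(2\cos\varphi-Z)\Phi.\tag{20}$$

The function $G$ is bounded and continuous.

We first prove tightness. For $p=1$, Lemma 5 and (7) give $|\nabla_xG|\le C\eta^{-2}M^2\vartheta$, uniformly in $x$ and $L$. Hence $|\mathbb E^+G-\mathbb EG|\le C\eta^{-2}\mathbb E[M^2\vartheta]$. By (20), inequality (10) holds for $p=1$ with a larger constant. As in Proposition 6, this gives tightness.

Given $\omega$, the growth step chooses $|x|\le m$ with probability at most $C_m(c+1/c)/\sqrt n$. By tightness, the chosen $|x|$ tends to infinity in probability. A move at $x$ multiplies $c$ by $1+O(x^{-2})$. So $\mathbb E^+F-\mathbb EF\to0$ for every bounded continuous $F$.

Now (20) gives (LE), and (19) gives (AR). Proposition 10 proves Theorem 4. Since every $\rho\in(0,1/\theta)$ occurs, it also completes the proof of Theorem 1. ∎

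### 6.2 Proof of Theorems 2 and 3

Constants may now depend on the weights. Let

$$X=\{\ell_i-x_N\},\qquad c_N=\sqrt{\frac{w_N(x_N+1)}{w_N(x_N)}},\qquad Y(z)=c_N\prod_{x\in X}\frac{z-x+\theta}{z-x}.$$

The numbers $c_N$ converge to a positive limit. Partial fractions give

$$Y=c_N+\theta\sum_x\frac{a_x}{z-x},\qquad Z=\frac1{c_N}-\theta\sum_x\frac{b_x}{z-x+1},\tag{21}$$

with $\sum a_x=Nc_N$ and $\sum b_x=N/c_N$.

We choose functions $r^\pm$ with $r^\pm(0)=1$ and Lipschitz constants $O(1/N)$.

- For Theorem 2, fix a smooth cutoff $h$ that equals 1 near $u$ and has compact support in the neighbourhood from assumption 3. With $t=(x_N+x)/N$, put $r^-(x)=h(t)$ and $r^+(x)=h(t)\psi_N(t)/c_N^2$.
- For Theorem 3, put $r^-(x)=1+\frac x{x_N+1}$ and $r^+(x)=1+\frac{\kappa x}{\kappa x_N+\tau_N}$.

By (16), we have exact detailed balance:

$$\mathbb E\sum_xr^+(x)\,a_xf(x,\omega^x)=\mathbb E\sum_xr^-(x-1)\,b_xf(x-1,\omega).\tag{22}$$

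In the classical ensembles, a move can leave the support only from $\ell_1=0$ or, for Krawtchouk, from $\ell_N=b$. The corresponding rate vanishes there, so (22) has no boundary terms.

Equation (22) gives (AR) at once. Define

$$\mathcal R_N(z)=c_N+\frac1{c_N}-\theta\sum_x\frac{(r^+(x)-1)a_x}{z-x}+\theta\sum_x\frac{(r^-(x-1)-1)b_x}{z-x+1}.$$

Since $|x|/|z-x|\le1+|z|/\eta$, we have $|\mathcal R_N(z)|\le C|z|/\eta$. Taking $f=\theta F/(z-x)$ in (22), for bounded $F$, gives

$$\mathbb E[(Y+Z-\mathcal R_N)F]=-\theta\,\mathbb E\sum_x\frac{r^+(x)a_x}{z-x}\nabla_xF.\tag{23}$$

Take $F=\Phi$ with $z,p,L$ fixed. By (8) and Lemma 5(c), replacing $r^+$ by 1 on the right costs $O(1/N)$. So (LE) reduces to

$$\mathbb E\big[(\mathcal R_N(z)-2\cos\varphi)\,\Phi\big]\to0.\tag{24}$$

*Theorem 3.* Here $r^\pm$ are linear. Use $\frac x{z-x}=-1+\frac z{z-x}$ and (21) to get

$$\mathcal R_N(z)=c_N+\frac1{c_N}+\theta N\Big(\frac{\kappa c_N}{\kappa x_N+\tau_N}-\frac1{c_N(x_N+1)}\Big)+O\Big(\frac{|z|M}N\Big).$$

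The deterministic part tends to $2\cos\varphi$ by hypothesis, and $M\Phi$ is bounded. This proves (24).

*Theorem 2.* Put

$$m_N^+=\frac1N\sum_xa_x\delta_{x/N},\qquad m_N^-=\frac1N\sum_xb_x\delta_{(x-1)/N},\qquad d_N^\pm(t)=\frac{r^\pm(Nt)-1}t.$$

The measures $m_N^\pm$ have bounded mass. The functions $d_N^\pm$ are bounded by $C/(1+|t|)$, and they converge uniformly outside each neighbourhood of 0. In this notation,

$$\mathcal R_N(z)=c_N+\frac1{c_N}+\theta\int\frac t{t-z/N}\,\big(d_N^+(t)\,m_N^+(dt)-d_N^-(t)\,m_N^-(dt)\big).\tag{25}$$

For $\operatorname{Im}\zeta>0$, assumption 1 gives, in probability,

$$Y(N\zeta)\to y(\zeta):=\sqrt{\psi(u)}\,\exp\Big(\theta\int\frac{\mu(dt)}{\zeta+u-t}\Big),\qquad Z(N\zeta)\to\frac1{y(\zeta)}.$$

By (21), the Stieltjes transforms of $m_N^\pm$ converge. So $m_N^\pm$ converge vaguely, in probability, to deterministic measures $m^\pm$.

Since $u$ is a Lebesgue point, as $\varepsilon\downarrow0$ we have

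$$\arg y(i\varepsilon)\to-\varphi,\qquad\varepsilon\,\partial_\varepsilon\log y(i\varepsilon)\to0.$$

The second limit gives $\varepsilon\,y(i\varepsilon)^{\pm1}\to0$. Hence $m^\pm$ have no atom at 0.

Formula (25) now shows two things. First, for each fixed $z$, $\mathcal R_N(z)$ converges in probability to a real constant $\mathcal R$ that does not depend on $z$. Second, $\mathcal R_N(i\varepsilon N)$ converges in probability to a constant that tends to $\mathcal R$ as $\varepsilon\downarrow0$.

To identify $\mathcal R$, take $F=1$ and $z=i\varepsilon N$ in (23). For fixed $\varepsilon$ all terms are bounded. Letting $N\to\infty$ and then $\varepsilon\downarrow0$ gives

$$y(i\varepsilon)+y(i\varepsilon)^{-1}\to\mathcal R.$$

The imaginary part of the left side is $(|y|-|y|^{-1})\sin\arg y$. Since $\mathcal R$ is real and $\sin\varphi>0$, we get $|y(i\varepsilon)|\to1$. Therefore $\mathcal R=2\cos\varphi$, and (24) follows by bounded convergence.

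In both cases Proposition 10 completes the proof. ∎
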